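\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{A finiteness theorem for relations among Hyodo--Kato periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

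\begin{abstract}
In a one-parameter family of projective varieties over a number field, we consider the fibres of bounded degree which are $p$-adically close, relative to their height, to a given smooth or semistable fibre.
We show that for all but finitely many of them, every polynomial relation of bounded degree among the Hyodo--Kato periods that is independent of the branch of the logarithm is invariant under monodromy.
Nothing is assumed about the periods of the given fibre.
We give applications to Frobenius matrices of hypersurfaces, to $\mathcal{L}$-invariants and to polylogarithms.

\medskip\noindent
\textsc{R\'esum\'e.}
Dans une famille \`a un param\`etre de vari\'et\'es projectives sur un corps de nombres, on consid\`ere les fibres de degr\'e born\'e qui sont $p$-adiquement proches, relativement \`a leur hauteur, d'une fibre lisse ou semi-stable donn\'ee.
Sauf pour un nombre fini d'entre elles, toute relation de degr\'e born\'e entre les p\'eriodes de Hyodo--Kato, ind\'ependante de la branche du logarithme, est invariante par monodromie.
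\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective variety over a number field, with semistable reduction at a place above $p$.
The isomorphism of Hyodo and Kato \cite{HK} identifies the log crystalline cohomology of the special fibre with the de Rham cohomology of $X$, after extension of scalars.
The latter has bases defined over the number field.
In such a basis, the Frobenius operator and the classes of cycles on the special fibre have $p$-adic coordinates, which we call Hyodo--Kato periods.
Following Andr\'e \cite{An2}, and Ancona and Fr\u{a}\c{t}il\u{a} \cite{AF} in the case of good reduction, one expects an analogue of Grothendieck's period conjecture: every algebraic relation among these numbers should have a geometric origin.
A first problem is to exclude unexpected relations of a given degree.

Suppose that $X=X_\xi$ moves in a family and that $\xi$ is $p$-adically small.
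Then the periods of $X_\xi$ are built from the values at $\xi$ of certain $G$-functions and from the periods of $X_0$.
The method of Bombieri \cite{Bo} and Andr\'e \cite{An1} controls the values of the $G$-functions.
It therefore applies to those relations from which the periods of $X_0$ can be eliminated, and this is how it is used for unlikely intersections (see for example \cite{DP}).
In general nothing is known about the periods of $X_0$, and they cannot be eliminated from a single relation.

For complex periods, Baldi, Binyamini and Urbanik \cite{BBU} used the estimates of Bombieri and Andr\'e to show that, under a large monodromy assumption, the fibres without unexpected relations of a given degree are dense.
For $\ell$-adic representations much more is true: by a theorem of Cadoret and Tamagawa \cite{CT}, only finitely many fibres of bounded degree are exceptional.
This raises the question of whether there is a finiteness theorem for $p$-adic periods.

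We prove such a theorem near an arbitrary smooth or semistable fibre.
Fix integers $d,\delta\geq 1$ and a real number $\theta>0$, which may be as small as we like, and consider the algebraic numbers $\xi$ with
\[
[\Q(\xi):\Q]\leq d,\qquad 0<|\xi|_p\leq \exp(-\theta h(\xi)),
\]
where $h$ is the logarithmic height.
We show in Theorem \ref{thm: main} that for all but finitely many such $\xi$, every relation of degree at most $\delta$, over a number field of degree at most $d$, which is satisfied by the Hyodo--Kato periods of $X_\xi$ is satisfied by their whole orbit under the connected monodromy group.
The heights of the coefficients of the relation are not restricted.
If $X_0$ is singular, the periods depend on a branch of the $p$-adic logarithm.
In this case we ask either that the relation hold for every branch, or that $\xi$ lie in a fixed multiplicative group of finite rank.

For instance, let $F_0+\xi F_1=0$ be a Lefschetz pencil of hypersurfaces of odd dimension, with $F_0$ smooth modulo $p$.
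For all but finitely many $\xi$ as above, the Frobenius matrix satisfies no relation of degree at most $\delta$ beyond those of its symplectic conjugacy class.
If the reduction is not supersingular, then for all but finitely many $\xi$ every Frobenius eigenclass which is defined over $\Q(\xi)$, on any power of $X_\xi$, is a linear combination of algebraic classes.

The proof treats the periods of $X_0$ as arbitrary $p$-adic constants and eliminates them by comparing several fibres.
This gives a relation among values of $G$-functions at points whose heights are widely separated.
We exclude it by an auxiliary function in several variables, as in the proof of Roth's theorem \cite{Ro}.

We do not prove the period conjecture itself for any single fibre.
The finite exceptional set depends on $d$ and $\delta$, so we obtain irrationality statements, but no transcendence statements.
As in Roth's theorem, we have no bound for the heights of the exceptional points.

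\subsubsection*{Overview of the paper}

In \S\ref{sec: G} we collect the properties of solutions of differential systems that we need.
A singularity at the origin is handled by a formal variable for $\log x$, as in the complexes of Kim and Hain \cite{KH} and of Ertl and Yamada \cite{EY}.
The Diophantine argument is in \S\ref{sec: independence}, and in \S\ref{sec: constants} we deduce a finiteness theorem for relations involving arbitrary constants.

In \S\ref{sec: HK} we compute the Hyodo--Kato maps of the fibres of a family and prove the main theorem.
We apply it to examples in \S\ref{sec: examples}, and compare it with classical results in \S\ref{sec: comparison}.

\section{$G$-matrices}\label{sec: G}

In this section we introduce the class of power series to which our method applies.

\begin{notation}
We fix a prime $p$ and an embedding $\Qb\subset\Cp$, and write $|\cdot|$ for the absolute value with $|p|=p^{-1}$.
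Let $k$ be a number field of degree $\kappa$, with ring of integers $O_k$.
We denote by $h$ the absolute logarithmic Weil height.
The height of a polynomial is the projective height of its vector of coefficients.
For $d\geq 1$ and $\theta>0$ we set
\[
\Sigma(d,\theta):=\{\xi\in\Qb^\times\mid [\Q(\xi):\Q]\leq d,\ \log|\xi|\leq-\theta h(\xi)\}.
\]
By Northcott's theorem, $h(\xi)\to\infty$ and $|\xi|\to 0$ along every infinite subset of $\Sigma(d,\theta)$.

A \emph{branch} of the logarithm is a homomorphism $\overline{\Q}_p^\times\to\Cp$ which is given by the usual series near $1$.
It is determined by $\log p$, which can be chosen freely.

A family of algebraic numbers has \emph{size at most $S$} if there is a positive integer $q\leq S$ such that the products of its members with $q$ are algebraic integers, all of whose complex conjugates have modulus at most $S$.
\end{notation}

If $P\in\Qb[x_1,\ldots,x_m]$ has partial degrees at most $D_i$ and coefficients of size at most $S$, then
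\begin{equation}\label{eq: height of value}
h(P(\xi_1,\ldots,\xi_m))\leq\sum_iD_ih(\xi_i)+\log S+\sum_i\log(D_i+1).
\end{equation}
We will also use Liouville's inequality
\begin{equation}\label{eq: Liouville}
\log|\gamma|\geq-[\Q(\gamma):\Q]\,h(\gamma)\qquad(\gamma\in\Qb^\times).
\end{equation}

\begin{definition}\label{def: G-matrix}
A \emph{$G$-matrix} is a matrix $Y=\sum_{l\geq0}Y_lx^l\in\GL_n(k[[x]])$ with $Y_0=1$ which satisfies the following conditions.
\begin{enumerate}
\item There is a matrix $A\in M_n(k(x))$, regular at $0$ and with $N:=A(0)$ nilpotent, such that $xY'=AY-YN$.
\item There is a constant $C\geq1$ such that for all $K\geq1$ the coefficients of $1,x,\ldots,x^K$ in the entries of $Y$ and $Y^{-1}$ have size at most $C^K$.
\end{enumerate}
We denote by $e$ the transcendence degree over $k(x)$ of the field generated by the entries of $Y$.
\end{definition}

Fix a $G$-matrix $Y$.
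Choose $b\in O_k[x]$ with $b(0)\neq0$ and $bA\in M_n(O_k[x])$, and let $\beta\geq1$ be an integer which bounds the degrees of $b$ and of the entries of $bA$.
We extend $x\frac{d}{dx}$ to the derivation $\partial$ of $k((x))[u]$ with $\partial u=1$.
Then condition (1) reads
\begin{equation}\label{eq: system}
\partial(Y\exp(Nu))=A\,Y\exp(Nu).
\end{equation}

By condition (2), the entries of $Y_l$ have absolute value at most $C^l$.
We call $\xi\in\Qb$ \emph{small} if $0<|\xi|<C^{-1}$ and $b(\xi)\neq0$.
All but finitely many elements of $\Sigma(d,\theta)$ are small.
For small $\xi$, the matrix $Y(\xi)$ is defined and congruent to $1$.
In particular, the entries of $Y(\xi)^{-1}$ have absolute value at most $1$.

To expand functions at $\xi$ we use the substitution
\begin{equation}\label{eq: substitution}
x=\xi(1+z),\qquad u=\log(1+z).
\end{equation}
It transforms $\partial$ into $(1+z)\frac{d}{dz}$.
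Let $g_\xi\in\GL_n(\Cp[[z]])$ be the image of $Y(x)\exp(Nu)Y(\xi)^{-1}$.
It is the solution of the system with value $1$ at $\xi$, so its coefficients are algebraic.
They are estimated by the following form of Galochkin's condition.

\begin{lemma}\label{lem: Taylor}
There are matrices $A_j\in M_n(k(x))$ and a constant $C_1$ with the following properties.
For small $\xi$ we have $g_\xi=\sum_{j\geq0}A_j(\xi)z^j$.
The entries of $b^jA_j$ are polynomials of degree at most $\beta j$.
For $J\geq1$, the coefficients of all $b^jA_j$ with $j\leq J$ have size at most $C_1^J$.
\end{lemma}

\begin{proof}
Define $A_j$ by $\binom{\partial}{j}(Y\exp(Nu))=A_jY\exp(Nu)$.
Under \eqref{eq: substitution}, the operator $\binom{\partial}{j}$ becomes $\frac{(1+z)^j}{j!}\frac{d^j}{dz^j}$, so the first assertion is Taylor's formula.
The second follows by induction from $A_0=1$ and
\[
(j+1)A_{j+1}=xA_j'+A_j(A-j).
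\]
For the third, we write
\[
A_j=\Bigl(\sum_{l\geq0}Y_l\binom{l+N}{j}x^l\Bigr)Y^{-1}.
\]
By the degree bound, the polynomials $b^jA_j$ with $j\leq J$ only involve the coefficients of $Y$ and $Y^{-1}$ of index at most $\beta J$.
Moreover, $\binom{l+N}{j}$ is the coefficient of $z^j$ in
\[
(1+z)^l\sum_{a<n}\frac{N^a}{a!}\log(1+z)^a.
\]
For $j\leq J$ and $l\leq\beta J$, these matrices have size at most exponential in $J$, because $\mathrm{lcm}(1,\ldots,J)$ grows at most exponentially.
The assertion now follows from condition (2).
\end{proof}

\begin{lemma}\label{lem: basis}
For small $\xi$, there are $e$ entries of $g_\xi$ which, together with $z$ and $\log(1+z)$, are algebraically independent over $\Cp$.
\end{lemma}

\begin{proof}
Let $\mathcal{M}\subset\Cp((x))$ be the fraction field of the ring of series converging for $|x|<C^{-1}$.
The substitution \eqref{eq: substitution} embeds it into $\Cp((z))$.
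The series $u=\log(1+z)$ is transcendental over $\mathcal{M}$.
Otherwise its normalised trace would be an element of $\mathcal{M}$ with derivative $1/x$, and $\Cp((x))$ contains no such element.

Since $k((x))$ and $\Cp$ are linearly disjoint over $k$, the entries of $Y$ have transcendence degree $e$ over $\Cp(x)$, and hence over $\Cp(x,u)$.
Over the latter field they generate the same extension as the entries of $g_\xi$.
\end{proof}

Let $\cZ\subset\mathbb{A}^1\times\GL_n$ be the Zariski closure over $k$ of the graph of $Y$.
By linear disjointness it is geometrically irreducible of dimension $e+1$.
For small $\xi$, its fibre $\cZ_\xi$ contains $Y(\xi)$ and has pure dimension $e$.
Irreducible components of $\cZ_\xi$ are always understood to be geometric ones.

We denote by $G_\xi\subset\GL_n$ the identity component of the differential Galois group of $\partial y=Ay$ at the base point $\xi$ if $N=0$, and the derived group of this component if $N\neq0$.

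\begin{lemma}\label{lem: stable}
For small $\xi$, every irreducible component of $\cZ_\xi$ is stable under left multiplication by $G_\xi$.
\end{lemma}

\begin{proof}
Let $T$ be a matrix of indeterminates, and let $I\subset k[x,(xb)^{-1}][T,u]$ be the ideal of polynomials which vanish at $T=Y\exp(Nu)$.
Since $u$ is transcendental over $k((x))$, the fibre at $\xi$ of the zero set of $I$ in $\GL_n\times\mathbb{A}^1$ is
\[
\cZ'_\xi=\{(T\exp(Nu),u)\mid T\in\cZ_\xi,\ u\in\mathbb{A}^1\}.
\]
By \eqref{eq: system}, $I$ is stable under the derivation given by $\partial T=AT$ and $\partial u=1$.
Hence its parts of bounded degree in $(T,u)$ are subconnections of tensor constructions on the system $\partial y=Ay$, $\partial u=1$.
It follows that $\cZ'_\xi$ is stable under the identity component $G'$ of the differential Galois group of this system.

The group $G'\subset\GL_n\times\mathbb{G}_a$ acts by $(\gamma,t)(T,u)=(\gamma T,u+t)$, and it surjects onto the identity component of the differential Galois group of $\partial y=Ay$.
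If $N=0$, then $\cZ'_\xi=\cZ_\xi\times\mathbb{A}^1$, so $G_\xi$ preserves $\cZ_\xi$.
If $N\neq0$, the derived group of $G'$ is $G_\xi\times\{0\}$.
It preserves the slice $u=0$ of $\cZ'_\xi$, which is $\cZ_\xi$.
In both cases $G_\xi$ is connected, so it preserves each component.
\end{proof}

\section{Values at points of separated heights}\label{sec: independence}

In this section we show that the values of a $G$-matrix at $m$ points of widely separated heights behave, up to a given degree, as if they had transcendence degree $me$.

\begin{theorem}\label{thm: independence}
Let $Y$ be a $G$-matrix with $e\geq1$, and let $m,d\geq1$ and $\theta>0$.
There is an $\varepsilon>0$ such that for every integer $E\geq1$ there is a constant $C_E\geq1$ with the following property.
Let $\xi_1,\ldots,\xi_m\in\Sigma(d,\theta)$ satisfy
\[
h(\xi_1)\geq C_E,\qquad h(\xi_{i+1})\geq C_E\,h(\xi_i)\quad(1\leq i<m).
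\]
Then the $\xi_i$ are small, and the monomials of degree at most $meE$ in the entries of $Y(\xi_1)^{-1},\ldots,Y(\xi_m)^{-1}$ span a $k$-subspace of $\Cp$ of dimension greater than $\varepsilon E^{me}$.
\end{theorem}

It is essential that $\varepsilon$ does not depend on $E$.
We will use Roth's lemma in the following form.

\begin{lemma}[{\cite[Lem.~6.3.7]{BG}}]\label{lem: Roth}
Let $\Delta\in\Qb[x_1,\ldots,x_m]$ be non-zero, with partial degrees at most $d_1,\ldots,d_m\geq1$.
Let $\xi_1,\ldots,\xi_m\in\Qb$ and $0<\sigma\leq\frac12$.
Suppose that $d_{i+1}\leq\sigma d_i$ for $i<m$ and that
\[
\min_id_ih(\xi_i)\geq\sigma^{-1}(h(\Delta)+4md_1).
\]
Then the Taylor expansion of $\Delta$ at $(\xi_1,\ldots,\xi_m)$ has a non-zero coefficient whose multi-index $j$ satisfies $\sum_ij_i/d_i\leq2m\sigma^{1/2^{m-1}}$.
\end{lemma}

The proof of the theorem occupies the rest of this section.
We set
\[
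\nu:=\kappa d^m,\qquad\eta:=\frac{\theta}{8\nu(m+\beta)},\qquad\varepsilon:=\frac{\eta^m}{2\kappa(2en)^m}.
\]
We fix $E$ and points $\xi_i$ as in the theorem, where $C_E$ is so large that they are small, and write $h_i:=h(\xi_i)$ and $Z_i:=Y(\xi_i)^{-1}$.
We assume that the span in the theorem has dimension at most $\varepsilon E^{me}$, and derive a contradiction for large $C_E$.

The constants $c_1,c_2$ below depend only on $Y,m,d,\theta$ and $E$.
We use a real parameter $\Lambda$, which tends to infinity while the $\xi_i$ stay fixed.
The terms $o(\Lambda)$ may depend on the $\xi_i$.
The \emph{weight} of a multi-index $j\in\mathbb{N}^m$ is $w(j):=\sum_ij_ih_i$.

Let $\mathcal{P}$ be the polynomial ring over $k$ in variables $x_i$, $u_i$ and the entries of $n\times n$ matrices $T_i$, for $1\leq i\leq m$.
For $F\in\mathcal{P}$ we denote by
\[
\widetilde F=\sum_{j,l\in\mathbb{N}^m}\widetilde F_{j,l}\,x^ju^l\in\Cp[[x_1,\ldots,x_m]][u_1,\ldots,u_m]
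\]
the result of the substitution $T_i=Y(x_i)\exp(Nu_i)Z_i$.
Applying \eqref{eq: substitution} in each variable, we obtain a homomorphism
\begin{gather*}
\lambda\colon\mathcal{P}\to\Cp[[z_1,\ldots,z_m]],\\
x_i\mapsto\xi_i(1+z_i),\qquad u_i\mapsto\log(1+z_i),\qquad T_i\mapsto g_{\xi_i}(z_i).
\end{gather*}
For each $i$ we select $e$ entries of $T_i$ according to Lemma \ref{lem: basis}.
Since $\bigotimes_i\Cp[[z_i]]$ injects into $\Cp[[z_1,\ldots,z_m]]$, the map $\lambda$ is injective on the subring generated by the $x_i$, the $u_i$ and the selected entries.

\begin{lemma}\label{lem: auxiliary}
For large $\Lambda$ there is a non-zero polynomial $F$ with integer coefficients in the $x_i$, the $u_i$ and the selected entries such that:
\begin{enumerate}
\item its degree in $x_i$ is at most $\eta\Lambda/h_i$, and its degree in each other variable is less than $E$;
\item $\widetilde F_{j,l}=0$ whenever $w(j)<\Lambda$;
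\item its coefficients have modulus at most $\exp(c_1\Lambda/h_1+o(\Lambda))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Pi:=\prod_i(\Lambda/h_i)$.
A polynomial as in (1) has at least $\eta^mE^{m(e+1)}\Pi$ coefficients.
For $\Lambda\geq h_m$ there are at most $2^m\Pi$ multi-indices of weight less than $\Lambda$.
The degree of $\widetilde F$ in $u_i$ is at most $(E-1)(1+e(n-1))<enE$.

Each $\widetilde F_{j,l}$ is a linear form in the coefficients of $F$, with coefficients in the span considered in the theorem.
We fix a $\Q$-basis of this span, independently of $\Lambda$.
Then (2) becomes a system of at most
\[
2^m\Pi\cdot(enE)^m\cdot\kappa\varepsilon E^{me}=\tfrac12\eta^mE^{m(e+1)}\Pi
\]
linear equations over $\Q$.

To estimate these equations, write the coefficients of the linear form $\widetilde F_{j,l}$ as polynomials in the entries of the $Z_i$.
The coefficients of these polynomials are sums of $\exp(o(\Lambda))$ terms.
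Each term is a constant from a fixed finite set times a product of at most $meE$ coefficients of $Y$ of index at most $\Lambda/h_1$.
By Definition \ref{def: G-matrix}, they have size at most $\exp(c_1\Lambda/h_1+o(\Lambda))$, where $c_1:=meE\log C$.
Passing to the fixed basis changes sizes by a factor independent of $\Lambda$.

There are at least twice as many unknowns as equations.
By Siegel's lemma, there is a non-zero integer solution which is bounded by the number of unknowns times the size of the equations.
\end{proof}

For non-zero $f\in\Cp[[z_1,\ldots,z_m]]$, let $\ind f$ be the least weight of a monomial which occurs in $f$, and let $\ind0:=\infty$.
This is a valuation.
The next lemma combines Roth's lemma with a determinant of the kind used by Siegel and Shidlovskii.

\begin{lemma}\label{lem: index}
If $C_E$ is large enough, then $\ind\lambda(F)\leq\eta\Lambda$ for large $\Lambda$.
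\end{lemma}

\begin{proof}
Let $\cD_i$ be the derivation of $\mathcal{P}$ which kills the variables with index different from $i$ and satisfies
\[
\cD_ix_i=b(x_i)x_i,\qquad\cD_iu_i=b(x_i),\qquad\cD_iT_i=b(x_i)A(x_i)T_i.
\]
These derivations commute.
Under $\lambda$, the derivation $\cD_i$ corresponds to $\partial/\partial z_i$ multiplied by a unit of $\Cp[[z_i]]$.
We have $\lambda(F)\neq0$.
If $\mu$ is a multi-index of least weight occurring in $\lambda(F)$, then $F^\ast:=\cD^\mu F$ therefore satisfies $\ind\lambda(F^\ast)=0$.

The polynomials of total degree at most $m(e+1)E$ in the $u_i$ and the entries of the $T_i$ form a free $k[x_1,\ldots,x_m]$-module.
It contains $F$ and is stable under the $\cD_i$, and its rank $r$ depends only on $n,m,e,E$.
Let $V_t$ be the span over $k(x_1,\ldots,x_m)$ of the derivatives $\cD^jF$ of total order at most $t$.
If $V_{t+1}=V_t$, then $V_t$ is stable under all $\cD_i$.
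Hence $V_{r-1}$ contains all derivatives of $F$.

Choose a basis $F_1,\ldots,F_\rho$ of $V_{r-1}$ among the derivatives of order less than $r$.
Let $\Delta\in O_k[x_1,\ldots,x_m]$ be a non-zero $\rho\times\rho$ minor of the matrix of their coordinates in the monomial basis.
By Cramer's rule we have $\Delta F^\ast=\sum_sB_sF_s$ with $B_s\in k[x_1,\ldots,x_m]$.
Each $\cD_i$ lowers the index by at most $h_m$, so
\begin{equation}\label{eq: index}
\ind\lambda(\Delta)\geq\min_s\ind\lambda(F_s)\geq\ind\lambda(F)-rh_m.
\end{equation}

For large $\Lambda$, the degree of $\Delta$ in $x_i$ is at most $d_i:=\lceil2r\eta\Lambda/h_i\rceil$, and
\[
h(\Delta)\leq rc_1\Lambda/h_1+o(\Lambda).
\]
Choose $0<\sigma\leq\frac12$ with $2m\sigma^{1/2^{m-1}}\leq\frac1{6r}$, and suppose that
\[
C_E\geq\frac2\sigma,\qquad C_E>\frac{c_1+8m\eta}{2\eta\sigma}.
\]
Then the hypotheses of Lemma \ref{lem: Roth} hold for large $\Lambda$.
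Since $d_ih_i\leq3r\eta\Lambda$ for large $\Lambda$, that lemma gives $\ind\lambda(\Delta)\leq\eta\Lambda/2$.
The assertion follows from \eqref{eq: index}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: independence}]
By Lemma \ref{lem: index} there is a multi-index $\mu$ with $w(\mu)\leq\eta\Lambda$ such that the coefficient of $z^\mu$ in $\lambda(F)$ is non-zero.
Let $\gamma\neq0$ be the product of this coefficient with $\prod_ib(\xi_i)^{\mu_i}$.

We first bound the height of $\gamma$.
By Lemma \ref{lem: Taylor}, $\gamma$ is the value at $(\xi_1,\ldots,\xi_m)$ of a polynomial over $k$ whose degree in $x_i$ is at most $\eta\Lambda/h_i+\beta\mu_i$.
This polynomial is a sum of $\exp(o(\Lambda))$ products, each with a number of factors bounded in terms of $m,e,E$.
The factors are monomials of $F$ in the $x_i$ with their coefficients, binomial coefficients, coefficients of $\log(1+z)$, powers of $b$, and entries of the matrices $b^jA_j$.
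All indices and exponents which occur are at most $\eta\Lambda/h_1$.
By Lemmas \ref{lem: Taylor} and \ref{lem: auxiliary}, the coefficients of the polynomial have size at most $\exp(c_2\Lambda/h_1+o(\Lambda))$.
Thus \eqref{eq: height of value} gives
\begin{equation}\label{eq: upper height}
h(\gamma)\leq(m+\beta)\eta\Lambda+c_2\Lambda/h_1+o(\Lambda).
\end{equation}

Next we bound $|\gamma|$.
The coefficients of $F$ and the entries of the $Z_i$ have absolute value at most $1$.
By the ultrametric inequality, $|\widetilde F_{j,l}|$ is at most $C^{j_1+\cdots+j_m}$ times a constant independent of $j,l$ and $\Lambda$.
The coefficient of $z^\mu$ in $\prod_i(1+z_i)^{j_i}\log(1+z_i)^{l_i}$ has absolute value at most $\prod_i\max(1,\mu_i)^{l_i}=\exp(o(\Lambda))$.
Moreover $|b(\xi_i)|\leq1$.
If $C_E\geq2\theta^{-1}\log C$, then $C|\xi_i|\leq\exp(-\theta h_i/2)$.
Since only multi-indices of weight at least $\Lambda$ occur in $\widetilde F$, we get
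\begin{equation}\label{eq: upper p-adic}
\log|\gamma|\leq-\theta\Lambda/2+o(\Lambda).
\end{equation}

The degree of $\gamma$ is at most $\nu$.
We combine \eqref{eq: Liouville}, \eqref{eq: upper height} and \eqref{eq: upper p-adic}, and let $\Lambda$ tend to infinity.
This gives
\[
\frac\theta2\leq\nu(m+\beta)\eta+\frac{\nu c_2}{h_1}=\frac\theta8+\frac{\nu c_2}{h_1},
\]
which is false if $C_E\geq8\nu c_2/\theta$.
None of the conditions imposed on $C_E$ depends on the $\xi_i$, so the theorem follows.
\end{proof}

\section{Relations involving arbitrary constants}\label{sec: constants}

We now allow relations whose coefficients involve a fixed tuple $c\in\Cp^a$, about which nothing is assumed.
By a polynomial \emph{of type $(d,\delta)$} we mean a polynomial of total degree at most $\delta$ with coefficients in a number field of degree at most $d$.

\begin{definition}
A small point $\xi$ is \emph{exceptional} for $(c,d,\delta)$ if there is a polynomial $R(X_1,\ldots,X_a,T)$ of type $(d,\delta)$ such that $R(c,Y(\xi))=0$, but $R(c,\cdot)$ does not vanish identically on any irreducible component of $\cZ_\xi$ which contains $Y(\xi)$.
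\end{definition}

\begin{theorem}\label{thm: constants}
Let $Y$ be a $G$-matrix, and let $a\geq0$, $d,\delta\geq1$ and $\theta>0$.
There is a constant $C'$ such that, for every $c\in\Cp^a$, the set $\Sigma(d,\theta)$ does not contain $a+1$ exceptional points with
\[
h(\xi_1)\geq C',\qquad h(\xi_{i+1})\geq C'h(\xi_i)\quad(1\leq i\leq a).
\]
In particular, it contains only finitely many exceptional points.
\end{theorem}

\begin{proof}
If $e=0$, the components of $\cZ_\xi$ are points and no $\xi$ is exceptional.
Suppose that $e\geq1$ and set $m:=a+1$.
Let $\xi_1,\ldots,\xi_m\in\Sigma(d,\theta)$ be exceptional, with polynomials $R_1,\ldots,R_m$.
We embed $\GL_n$ into affine space by $T\mapsto(T,T^{-1})$, and consider the closed subset
\[
\mathcal{T}\subset\mathbb{A}^a\times\cZ_{\xi_1}\times\cdots\times\cZ_{\xi_m}
\]
defined by the equations $R_i(X,T_i)=0$.
It contains the $\Cp$-point $\omega:=(c,Y(\xi_1),\ldots,Y(\xi_m))$.

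By the definition of exceptional points, the fibre of $\mathcal{T}$ above $c$ has local dimension at most $m(e-1)$ at $\omega$.
Let $\mathcal{T}_0$ be an irreducible component of $\mathcal{T}$ over $\Qb$ which contains $\omega$.
The theorem on the dimension of fibres gives
\[
\dim\mathcal{T}_0\leq a+m(e-1)=me-1.
\]

The set $\mathcal{T}$ is defined over an extension of $k$ of degree at most $d^{2m}$, by equations whose degrees are bounded in terms of $\cZ$ and $\delta$.
By B\'ezout's inequality, the sum of the degrees of its irreducible components is bounded.
Hence the union $\mathcal{W}$ of the conjugates of $\mathcal{T}_0$ over $k$ has degree at most a constant $c_0$, which depends only on $Y,a,d,\delta$.

On a geometrically reduced variety of pure dimension $s$ and degree at most $c_0$, the polynomials of degree at most $D$ span a space of dimension at most $c_0\binom{D+s}{s}$ by \cite{Ch}.
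As $\mathcal{W}$ is defined over $k$ and contains $\omega$, the span in Theorem \ref{thm: independence} has dimension at most $c_0(meE+1)^{me-1}$.

Choose $E$ such that this number is at most $\varepsilon E^{me}$.
This choice is independent of $c$ and of the $\xi_i$, and Theorem \ref{thm: independence} shows that $C':=C_E$ has the required property.
The last assertion follows from Northcott's theorem.
\end{proof}

For small $\xi$ and a branch of the logarithm we set
\begin{equation}\label{eq: Psi}
\Psi_\xi:=Y(\xi)\exp(N\log\xi).
\end{equation}

\begin{corollary}\label{cor: invariance}
Let $Y$ be a $G$-matrix, $c\in\Cp^a$, $d,\delta\geq1$ and $\theta>0$.
\begin{enumerate}
\item For all but finitely many $\xi\in\Sigma(d,\theta)$ the following holds.
If $R$ is of type $(d,\delta)$ and $R(c,\Psi_\xi)=0$ for every branch, then $R(c,\gamma\Psi_\xi)=0$ for every $\gamma\in G_\xi(\Cp)$ and every branch.
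\item Fix a branch and a subgroup $\Gamma\subset\Qb^\times$ of finite rank.
For all but finitely many $\xi\in\Sigma(d,\theta)\cap\Gamma$ the following holds.
If $R$ is of type $(d,\delta)$ and $R(c,\Psi_\xi)=0$, then $R(c,\gamma\Psi_\xi)=0$ for every $\gamma\in G_\xi(\Cp)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), write $R(X,T\exp(Nu))=\sum_lR_l(X,T)u^l$.
The $R_l$ are of type $(\kappa d,\delta)$.
Since $|\xi|\neq1$, the number $\log\xi$ takes every value as the branch varies.
Thus $R_l(c,Y(\xi))=0$ for all $l$.
If $\xi$ is not exceptional for $(c,\kappa d,\delta)$, then each $R_l(c,\cdot)$ vanishes on a component of $\cZ_\xi$ through $Y(\xi)$.
By Lemma \ref{lem: stable} it vanishes on $G_\xi Y(\xi)$.
We conclude by Theorem \ref{thm: constants}.

For (2), let $\gamma_1,\ldots,\gamma_s\in\Gamma$ give a basis of $\Gamma\otimes\Q$.
For $\xi\in\Gamma$ we have $\log\xi=\sum_jr_j\log\gamma_j$ with $r_j\in\Q$.
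The polynomial
\[
R\Bigl(X,\ T\exp\bigl(N\textstyle\sum_jr_jX'_j\bigr)\Bigr)
\]
is of type $(\kappa d,n\delta)$.
We argue as before, with the constants $(c,\log\gamma_1,\ldots,\log\gamma_s)$.
\end{proof}

\section{Hyodo--Kato periods}\label{sec: HK}

In this section we identify \eqref{eq: Psi} with the Hyodo--Kato map and deduce the main theorem.

Let $S\subset\mathbb{A}^1_k$ be an open neighbourhood of $0$, and let $f\colon\mathcal{X}\to S$ be a flat projective morphism from a smooth $k$-variety.
We assume that $f$ is smooth outside $0$ and that the fibre $X_0$ is a reduced divisor with strict normal crossings.
The fibre $X_0$ may be smooth.
By semistable reduction, any smooth projective family over a non-empty open subset of the line acquires this form at a given point, after a finite extension of $k$ and the extraction of a root of the local coordinate.

Fix an integer $i$.
The module $\cH:=R^if_\ast\Omega^\bullet_{\mathcal{X}/S}(\log X_0)$ is locally free and commutes with base change, and its Gau\ss--Manin connection has nilpotent residue at $0$ \cite{St}.
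It is free, because $S$ is open in $\mathbb{A}^1_k$.
In a basis, horizontal sections are the solutions of a system $\partial y=Ay$, where $A$ is regular at $0$ and $N=A(0)$ is nilpotent.
If $X_0$ is smooth, then $N=0$.

Let $Y$ be the unique formal solution of $xY'=AY-YN$ with $Y(0)=1$.
Formal solutions with algebraic coefficients of differential equations of geometric origin are $G$-functions \cite[Ch.~V, Appendix]{An1}.
This applies to the entries of $Y$, and by Poincar\'e duality to those of $Y^{-1}$.
Thus $Y$ is a $G$-matrix.

The connection has regular singularities, and its connected algebraic monodromy group is semisimple \cite[\S4.2]{De1}.
Therefore $G_\xi$ is the de Rham form of this group, acting on $\cH_\xi=H^i_\dR(X_\xi)$.

\begin{definition}
Let $v$ be the place of $k$ induced by $\Qb\subset\Cp$.
We call $v$ \emph{good} if the following conditions hold.
\begin{enumerate}
\item The field $k_v$ is unramified over $\Q_p$, with ring of integers $W=W(\mathbb{F}_q)$, and $S$ contains the open unit disk.
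\item The pull-back of $\mathcal{X}$ to $W[[x]][1/p]$ extends to a projective $W[[x]]$-scheme $\mathfrak{X}$ which is, \'etale locally, smooth over $W[[x]][t_1,\ldots,t_r]/(t_1\cdots t_r-x)$ for some $r\geq1$.
\end{enumerate}
\end{definition}

By spreading out, all but finitely many places are good.
From now on we assume that $v$ is good, and endow $\mathfrak{X}$ and $W[[x]]$ with the log structures defined by $x=0$.
Let $D$ be the $i$th rational log crystalline cohomology group of the closed fibre of $\mathfrak{X}$.
The fibre of $\mathfrak{X}$ at $x=0$ is a log smooth lifting of the closed fibre, so $D=\cH_0\otimes_kk_v$ by \cite[Thm.~6.4]{Ka}.

For small $\xi$, the base change of $\mathfrak{X}$ along $x\mapsto\xi$ is a log smooth model of $X_\xi$ of Cartier type, over the ring of integers of $K:=k_v(\xi)$.
We use this model to form the Hyodo--Kato map of $X_\xi$.
The following description is familiar when $\xi$ is a uniformiser; compare \cite[\S\S3--4]{EY}.
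We include a proof because we need it for $\xi$ of arbitrary valuation.

\begin{proposition}\label{prop: HK}
For small $\xi$, the Hyodo--Kato cohomology of $X_\xi$ is obtained from $D$ by extension of scalars, compatibly with Frobenius.
For a given branch of the logarithm, the Hyodo--Kato map
\[
D\otimes_{k_v}\Cp\longrightarrow H^i_\dR(X_\xi)\otimes_{k(\xi)}\Cp
\]
has the matrix $\Psi_\xi=Y(\xi)\exp(N\log\xi)$.
\end{proposition}

\begin{proof}
Let $\pi$ be a uniformiser of $K$, and let $W'$ be the ring of Witt vectors of its residue field.
We may write $\xi=\zeta\pi^\ell\alpha(\pi)$, where $\zeta\in W'^\times$ is a Teichm\"uller representative and $\alpha(s)\in1+sW'[s]$.
Consider the morphism of log rings
\[
W[[x]]\to W'[[s]],\qquad x\mapsto\iota(s):=\zeta s^\ell\alpha(s).
\]
The pull-back of $\mathfrak{X}$ is log smooth over $W'[[s]]$, and its fibre at $s=\pi$ is our model of $X_\xi$.
The induced morphism between the log points $s=0$ and $x=0$ commutes with Frobenius, because $\zeta$ is a Teichm\"uller representative.
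The first assertion follows by base change.

Let $R_{\mathrm{PD}}\subset W'[1/p][[s]]$ be the $p$-adically completed divided power envelope of the map $W'[s]\to O_K/p$ given by $s\mapsto\pi$.
The rational log crystalline cohomology of the model over $R_{\mathrm{PD}}$ is the pull-back of $\cH$ to $R_{\mathrm{PD}}[1/p]$.
Its specialisation to $s=0$ has a unique section which commutes with Frobenius.
For the branch with $\log\pi=0$, the Hyodo--Kato map is this section evaluated at $s=\pi$ (see \cite[\S5]{HK}, \cite[\S4.4]{Ts} and \cite[\S6]{EY}).

The section also intertwines the residue with the connection along $s\frac{d}{ds}$.
Indeed, the failure to do so is a map $\tau$ which vanishes at $s=0$ and satisfies $\tau\varphi=p\varphi\tau$.
Since $\varphi$ is bijective on $D$, the values of $\tau$ are divisible by $s^{p^j}$ as formal series for all $j$, so $\tau=0$.
The matrix $B(s)$ of the section therefore satisfies
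\[
B(0)=1,\qquad sB'=\frac{s\iota'}{\iota}\,A(\iota)\,B-\ell BN.
\]
As $N$ is nilpotent, this system has only one formal solution.
A direct calculation shows that it is $Y(\iota(s))\exp(N\log\alpha(s))$.
This series converges for $|s|\leq|\pi|$, and
\[
B(\pi)=Y(\xi)\exp(N\log\alpha(\pi)).
\]

By the rule for changing the branch \cite[\S4]{EY}, the Hyodo--Kato map for an arbitrary branch is the value at $s=\pi$ of the horizontal matrix $B(s)\exp(\ell N\log s)$.
Since $\log\xi=\ell\log\pi+\log\alpha(\pi)$, this value is $\Psi_\xi$.
\end{proof}

Fix any basis of $D\otimes\Cp$, for instance one which contains a maximal independent set of cycle classes.
Let $\Omega_\xi$ be the matrix of the Hyodo--Kato map with respect to this basis and our algebraic basis of $H^i_\dR(X_\xi)$.
Let $\Phi$ be the $q$-power Frobenius of $D$, which is linear, and let
\[
\Phi_\xi:=\Psi_\xi\Phi\Psi_\xi^{-1}
\]
be the induced operator on de Rham cohomology.
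If the residue field of $K$ is $\mathbb{F}_{q^j}$, then $\Phi_\xi^j$ is the usual linearised Frobenius of $X_\xi$.

\begin{theorem}\label{thm: main}
Suppose that $v$ is good, and let $d,\delta\geq1$ and $\theta>0$.
For all but finitely many $\xi\in\Sigma(d,\theta)$, the following holds for every polynomial $R$ of type $(d,\delta)$ in the entries of two $n\times n$ matrices.
If $R(\Omega_\xi,\Phi_\xi)=0$ for every branch of the logarithm, then
\[
R(\gamma\Omega_\xi,\ \gamma\Phi_\xi\gamma^{-1})=0\qquad\text{for all }\gamma\in G_\xi(\Cp)
\]
and every branch.
The same statement holds for one fixed branch if $\xi$ is restricted to a subgroup of $\Qb^\times$ of finite rank.
If $X_0$ is smooth, then $\Omega_\xi$ and $\Phi_\xi$ do not depend on the branch.
\end{theorem}

\begin{proof}
By Proposition \ref{prop: HK} we have $\Omega_\xi=\Psi_\xi\Omega$ for a matrix $\Omega\in\GL_n(\Cp)$ which is independent of $\xi$.
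Let $c$ consist of the entries of $\Omega$ and $\Phi$.
The expression
\[
\det(T)^\delta\,R(T\Omega,\ T\Phi T^{-1})
\]
is a polynomial of type $(d,(n+2)\delta)$ in $c$ and the entries of $T$.
Now apply Corollary \ref{cor: invariance}.
The last assertion holds because $N=0$ in that case.
\end{proof}

\section{Examples: hypersurfaces, Tate curves and polylogarithms}\label{sec: examples}

In this section we make the results explicit in three cases.
In the first, we obtain a statement about tensors of all degrees.

Let $F_0,F_1\in\Z[t_0,\ldots,t_{i+1}]$ be forms of the same degree at least $3$, where $i$ is odd.
Suppose that they span a Lefschetz pencil over $\Qb$ and that the hypersurface $F_0=0$ is smooth modulo $p$.
Let $X_\xi$ be the hypersurface $F_0+\xi F_1=0$, and let $\Phi$ be the Frobenius on the middle crystalline cohomology of the reduction of $X_0$.
The following corollary applies for example to the numbers $\xi=p^j/t$, where $t$ is an integer prime to $p$ with $1\leq t\leq p^{j/\theta}$ and $\theta\leq1$.

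\begin{corollary}\label{cor: hypersurfaces}
Let $d,\delta\geq1$ and $\theta>0$.
For all but finitely many $\xi\in\Sigma(d,\theta)$ we have the following.
\begin{enumerate}
\item Every polynomial of type $(d,\delta)$ which vanishes at $\Phi_\xi$ vanishes on its conjugacy class under $\Sp(H^i_\dR(X_\xi))$.
\item Suppose that no power of $\Phi$ is a scalar, and let $L\ni\xi$ be a number field of degree at most $d$.
For every $a\geq1$, every class in $H^\ast_\dR(X_\xi^a/L)$ which is an eigenvector of a power of Frobenius is an $L$-linear combination of classes of algebraic cycles.
\end{enumerate}
\end{corollary}

\begin{proof}
The place $p$ is good for the family of smooth members of the pencil, and $G_\xi$ is the full symplectic group \cite[Thm.~5.10]{De2}.
Thus (1) is a special case of Theorem \ref{thm: main}.

For (2), choose $j\geq1$ such that the Zariski closure over $\Cp$ of the group generated by $\Phi^j$ is connected, and put $\Theta:=\Phi_\xi^j$.
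In any tensor power of $H^i_\dR(X_\xi)$, an eigenvector of a power of $\Phi_\xi$ is an eigenvector of $\Theta$.
We discard finitely many $\xi$ so that (1) holds with $\delta=jn$.

Let $H\subset\mathrm{GSp}$ be the smallest algebraic subgroup defined over $L$ with $\Theta\in H(\Cp)$.
Its image in $\mathrm{PGSp}$ is infinite.
Hence the projection $\mathfrak{h}$ of $\mathrm{Lie}\,H$ to $\mathfrak{sp}$ is a non-zero $L$-subspace, and it is stable under conjugation by $\Theta$.
This stability is expressed by polynomial equations of type $(d,jn)$ in $\Phi_\xi$.

By (1), $\mathfrak{h}$ is stable under all symplectic conjugates of $\Theta$.
These generate the simple group $\mathrm{PGSp}(\Cp)$.
It follows that $\mathfrak{h}=\mathfrak{sp}$, and taking commutators we get $H\supset\Sp$.

Outside the middle degree, the cohomology of $X_\xi$ is spanned by powers of the hyperplane class.
Thus the K\"unneth components of a class as in (2) are $L$-rational eigenvectors of $\Theta$ in tensor powers of $H^i_\dR(X_\xi)$, multiplied by hyperplane classes.
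The stabiliser of the line spanned by such an eigenvector contains $H$, so the eigenvector is invariant under $\Sp$.
By the first fundamental theorem of invariant theory, it is a linear combination of products of copies of the middle K\"unneth component of the diagonal.
This component is algebraic.
\end{proof}

\begin{remark}
If $\Phi$ has distinct eigenvalues, the conjugacy class in (1) consists of all symplectic similitudes with multiplier $p^i$ and the same characteristic polynomial as $\Phi$.
The corollary then says that Poincar\'e duality and the zeta function of the reduction account for all relations of type $(d,\delta)$.
\end{remark}

Next we consider a degenerate fibre.
For $j\in\Qb$ with $|j|>1$, let $q_j$ be the parameter of the Tate curve with invariant $j$, and let
\[
\mathcal{L}(j):=\frac{\log q_j}{\mathrm{ord}_p\,q_j},
\]
where we use the branch with $\log p=0$.
It is known that $\mathcal{L}(j)\neq0$ \cite{BDGP}.

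\begin{corollary}
Let $\Gamma\subset\Qb^\times$ be a subgroup of finite rank.
There are only finitely many $j\in\Gamma$ with $|j|>1$ and $j^{-1}\in\Sigma(d,\theta)$ for which $\mathcal{L}(j)$ is algebraic of degree at most $d$.
\end{corollary}

\begin{proof}
Put $x=j^{-1}$.
The hypergeometric equation
\[
\partial^2y=1728x\bigl(\partial+\tfrac1{12}\bigr)\bigl(\partial+\tfrac5{12}\bigr)y
\]
has solutions $y_0$ and $y_0u+y_1$, where $y_0\in1+x\Q[[x]]$ and $y_1\in x\Q[[x]]$ are $G$-functions.
It is classical that $\log(q_j/x)=y_1/y_0$ and that the connected differential Galois group is $\mathrm{SL}_2$.
The matrix
\[
Y=\begin{pmatrix}y_0&y_1\\ \partial y_0&y_0+\partial y_1\end{pmatrix}
\]
has determinant $(1-1728x)^{-1/2}$, and it is a $G$-matrix with $N=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.

Let $\xi=j^{-1}$ be sufficiently small, and suppose that $t:=\log q_j$ is algebraic of degree at most $d$.
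The vanishing of the first entry of the non-zero vector $\Psi_\xi\binom{-t}{1}$ is a relation of type $(d,1)$.
It is not invariant under $\mathrm{SL}_2$, so the claim follows from Corollary \ref{cor: invariance} (2).
\end{proof}

Finally, let $\mathrm{Li}_1,\mathrm{Li}_2,\ldots$ be Coleman's polylogarithms \cite{Co} for a fixed branch.

\begin{corollary}
Let $t\in\Qb\setminus\{0,1\}$ and $r\geq1$.
For all but finitely many $\xi\in\Sigma(d,\theta)$, no non-zero polynomial of type $(d,\delta)$ vanishes at
\[
\bigl(\log(t+\xi),\ \mathrm{Li}_1(t+\xi),\ \ldots,\ \mathrm{Li}_r(t+\xi)\bigr).
\]
\end{corollary}

\begin{proof}
Together with the constant $1$, these functions form a solution near $x=0$ of a unipotent system which is regular at $0$.
This solution is $Y(x)c$ for some $c\in\Cp^{r+2}$.
The entries of $Y$ are iterated integrals of $dx/(t+x)$ and $dx/(1-t-x)$, so $Y$ is a $G$-matrix with $N=0$.

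The complex functions $\log,\mathrm{Li}_1,\ldots,\mathrm{Li}_r$ are algebraically independent over the field of rational functions.
Hence $G_\xi$ has a dense orbit on the affine hyperplane of vectors with first coordinate $1$.
Orbits of unipotent groups are closed, so the action is transitive.
Now apply Corollary \ref{cor: invariance} (1).
\end{proof}

\section{Comparison with classical Diophantine results}\label{sec: comparison}

We close with two special cases of Theorem \ref{thm: constants}, which explain the form of the statement.

\begin{remark}
For $a=0$, the theorem bounds the heights of the exceptional points.
This is a statement of the type proved by Bombieri \cite{Bo} and Andr\'e \cite{An1}, and the proof uses only one variable.
For $a>0$, the theorem shows that the heights of the exceptional points which exceed $C'$ lie in at most $a$ intervals of the form $[H,C'H]$.
It does not locate these intervals.
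No bound independent of $c$ can do so, since the entries of $Y(\xi)$ for any given $\xi$ may be among the constants.
\end{remark}

\begin{remark}
Let $Y=\left(\begin{smallmatrix}1&\log(1+x)\\0&1\end{smallmatrix}\right)$, and let $c$ consist of the logarithms of generators of a finitely generated group $\Gamma\subset\Qb^\times$.
Every small $\xi$ with $1+\xi\in\Gamma$ is exceptional.
Theorem \ref{thm: constants} therefore contains the classical consequence of the $p$-adic Roth theorem that only finitely many $\gamma\in\Gamma$ satisfy $0<|\gamma-1|\leq\exp(-\theta h(\gamma))$.

For $\Gamma=(1+p)^\Z$, the exceptional points $(1+p)^{p^j}-1$ tend to $0$.
Thus, as long as arbitrary constants are allowed, the condition $\log|\xi|\leq-\theta h(\xi)$ cannot be replaced by the condition that $\xi$ lie in a fixed disk.
\end{remark}

\end{document}
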